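\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\e}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}

\begin{document}
\title[Positive Lyapunov Exponents for Monotone Potentials]{Positive Lyapunov
Exponents for Monotone Potentials and the Instability of the Fibonacci
Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Schr\"odinger operators with Lipschitz monotone quasi-periodic
potentials have positive Lyapunov exponent at every energy, for every nonzero
coupling and every irrational frequency. This answers a question of
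Jitomirskaya and Kachkovskiy. The same result holds over the skew-shift and in
the presence of a bounded ergodic background. For Diophantine frequencies we
deduce uniform localization at all couplings and all phases. In particular,
the fractal dimension of the spectrum and the anomalous transport of the
Fibonacci Hamiltonian are destroyed, at every coupling, by arbitrarily small
explicit perturbations.
\end{abstract}

\maketitle

\section{Introduction}

Consider the family of Schr\"odinger operators
\begin{equation}\label{oper}
[H_x u](n) = u(n+1) + u(n-1) + V_x(n) u(n), \qquad V_x(n) = f(x+n\alpha),
\end{equation}
acting in $\ell^2(\Z)$. The frequency $\alpha$ is irrational, and the sampling
function $f$ is defined on $\T = \R/\Z$, which we identify with $[0,1)$. We
call $f$ \textit{monotone} if it is bounded and nondecreasing on $[0,1)$. We
call it \textit{$\gamma$-monotone}, where $\gamma > 0$, if in addition
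$$
f(y) - f(x) \ge \gamma (y-x) \quad \text{ for } 0 \le x \le y < 1.
$$
The basic $\gamma$-monotone example is the sawtooth $f(x) = \lambda x$. The
best known monotone example is the Fibonacci Hamiltonian,
$$
f = \lambda \chi_{[1-\alpha,1)}, \qquad \alpha = \phi^{-1}, \qquad
\phi = \frac{\sqrt5+1}{2}.
$$

The Fibonacci Hamiltonian models a one-dimensional quasicrystal, and it is
critical for every $\lambda > 0$. To explain this, recall the transfer
matrices and the Lyapunov exponent,
$$
A_n(x,E) = \prod_{j=n-1}^{0}
\begin{pmatrix} E - V_x(j) & -1 \\ 1 & 0 \end{pmatrix}, \qquad
L(E) = \inf_{n \ge 1} \frac1n \int_\T \log \|A_n(x,E)\| \, dx .
$$
In the Fibonacci case $L$ vanishes on the whole spectrum $\Sigma_\lambda$,
which has Lebesgue measure zero \cite{BIST,Su}, and the spectral measures are
singular continuous \cite{DL}. Damanik, Embree, Gorodetski, and
Tcheremchantsev \cite{DEGT} showed that
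$\dim \Sigma_\lambda \cdot \log \lambda \to \log(1+\sqrt2)$ as
$\lambda \to \infty$, and that this dimension is a lower bound for the
exponents $\alpha_u^\pm$ that describe the front of a wavepacket. The theory
was extended to all couplings in \cite{DGY}.

We want to know whether any of this survives when the flat pieces of $f$ are
tilted. The decisive question is whether $L$ still has zeros. Damanik and
Killip \cite{DK} proved that $L(E) > 0$ for almost every $E$ when $f$ is
piecewise continuous and has a jump. This does not settle the matter, since it
applies to the Fibonacci Hamiltonian as well. Moreover, a single zero of $L$
can already produce transport \cite{DT,JSS}.

Jitomirskaya and Kachkovskiy \cite{JK} studied $\lambda f$ with $f$ Lipschitz
continuous on $[0,1)$ and $\gamma$-monotone. For Diophantine $\alpha$ they
proved localization at every coupling and almost every phase. For large
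$\lambda$ they also proved $\inf_E L(E) > 0$, and hence uniform localization at
every phase. They asked whether these last two statements hold for all
$\lambda > 0$ \cite[Section~3]{JK}. The main goal of this paper is to prove
that they do.

Our argument works for more general dynamics. Let $S$ be an invertible measure
preserving map of a standard probability space $(X,m)$, let $a : X \to \T$ be
measurable, and put
$$
\Omega = X \times \T, \qquad \PP = m \times \mathrm{Leb}, \qquad
T(\xi,x) = (S\xi, x + a(\xi)).
$$
We write $T^n(\xi,x) = (S^n\xi, x + a_n(\xi))$. For measurable
$f : \Omega \to \R$, define $H_\omega$, $A_n$, and $L$ using the potential
$V_\omega(n) = f(T^n \omega)$. We call $f$ monotone or $\gamma$-monotone if it
is bounded and every $f(\xi,\cdot)$ has that property. With $\|\cdot\|$
denoting the distance to $\Z$, we impose the following condition on close
returns.
\begin{itemize}
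\item[(R)] For every $\e > 0$ there is $\sigma \in (0,\e)$ such that, for
arbitrarily small $h > 0$,
$$
m\big( \{ \xi : \|a_n(\xi)\| < h \text{ for some } 0 < |n| \le \sigma/h \}
\big) < \e .
$$
\end{itemize}
This holds when $a \equiv \alpha$ is irrational. Indeed, take $\sigma < 1/4$
and $h = 2\sigma/q$, where $q$ is a continued fraction denominator of
$\alpha$. Since $\|n\alpha\| > 1/(2q)$ for $0 < |n| < q$, the set is empty.
The condition also holds when $a_n$ is uniformly distributed for each
$n \neq 0$, since the measure is then at most $4\sigma$. This covers the
skew-shift $T(\xi,x) = (\xi+\alpha,x+\xi)$.

\begin{theorem}\label{main}
Suppose $T$ is ergodic and satisfies {\rm (R)}. Let $f$ be monotone, and
assume that $K = \{ \partial_x f > 0 \}$ has positive measure. Let $r$ be the
least positive integer with $\PP(K \cap T^{-r}K) > 0$.
\\[1mm]
{\rm (a)} The Lyapunov exponent vanishes at no more than $r-1$ energies, and
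$r \le 1/\PP(K)$.
\\[1mm]
{\rm (b)} If $f$ is $\gamma$-monotone, then $\inf_{E \in \R} L(E) > 0$.
\end{theorem}

Thus the Lyapunov exponent of a monotone potential can have infinitely many
zeros only if $f' = 0$ almost everywhere, as in the Fibonacci case. The
following special cases are immediate.

\begin{coro}\label{examples}
Let $f : \T \to \R$ be $\gamma$-monotone, $\alpha$ irrational, and
$\lambda > 0$. Then $\inf_E L(E) > 0$ for each of the following families of
potentials:
\\[1mm]
{\rm (a)} $\lambda f(x+n\alpha)$;
\\[1mm]
{\rm (b)} $\lambda f\big(x + n\xi + \binom{n}{2}\alpha\big)$;
\\[1mm]
{\rm (c)} $g(S^n\xi) + \lambda f(x+n\alpha)$, where $g$ is bounded and
measurable and the product of $S$ with the rotation by $\alpha$ is ergodic.
\end{coro}

For a given ergodic $S$, the condition in (c) excludes only countably many
$\alpha$. So an arbitrarily weak sawtooth makes the exponent of any bounded
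ergodic potential positive at all energies.

Let us compare this with earlier work. The lower bound for $L$ in \cite{JK}
comes from the Thouless formula, and it is void unless $\lambda\gamma > 2e$.
Localization in the regime $L > 0$ has since been extended to much larger
classes of monotone functions \cite{JK2,JLS}, and Cantor spectrum is studied in
\cite{JS}. To our knowledge, positivity at small coupling was known only for
almost every energy. Avila \cite{A} obtained positivity at all energies and
couplings for certain limit-periodic potentials, built by successive
approximation. For the skew-shift with the cosine as sampling function,
positivity is known for large $\lambda$ \cite{BGS} and conjectured for all
$\lambda > 0$ \cite{B}. Corollary~\ref{examples}(b) proves the analogue of that
conjecture for $\gamma$-monotone functions. It says nothing about the cosine.

\bigskip

We now return to \eqref{oper} and describe the consequences for quantum
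dynamics. A family of operators is \textit{uniformly localized with exponent}
$\beta \in (0,1]$ if there are $C,c > 0$ with the following property. Every
member $H$ has an orthonormal basis of eigenfunctions $\psi$, with centers
$n_\psi \in \Z$, such that
\begin{equation}\label{ule}
|\psi(n)| \le C |\psi(n_\psi)| \, e^{-c|n-n_\psi|^\beta}, \qquad
\sup_{t \in \R} |\langle \delta_n, e^{-itH} \delta_m \rangle|
\le C e^{-c|n-m|^\beta}.
\end{equation}
In this case all moments of the position operator stay bounded, and
$\alpha_u^\pm = 0$.

\begin{theorem}\label{loc}
Let $f$ be $\gamma$-monotone for some $\gamma > 0$. Let $\alpha$ be
Diophantine, that is, $\|n\alpha\| \ge c|n|^{-\tau}$ for some $c,\tau > 0$ and
all $n \neq 0$. Then $\{H_x\}_{x \in \T}$ is uniformly localized with exponent
one.
\end{theorem}

This applies to the tilted Fibonacci potential. The perturbation can also be
given finitely many values. For $\alpha = \phi^{-1}$, let $y'$ denote the
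Galois conjugate of $y \in \mathbb{Q}(\sqrt5)$, and define the finite set $B_k$
and the rounding map $b_k$ by
$$
B_k = \{ y \in [0,1) : ky \in \Z[\alpha], \ |y'| \le 4 \}, \qquad
b_k(x) = \max \{ y \in B_k : y \le x \}.
$$

\begin{theorem}\label{fib}
Let $\alpha = \phi^{-1}$, $\lambda \ge 0$, and $\mu > 0$.
\\[1mm]
{\rm (a)} For $f(x) = \lambda \chi_{[1-\alpha,1)}(x) + \mu x$, the family
$\{H_x\}$ is uniformly localized with exponent one, and its spectrum has
Lebesgue measure exactly $\mu$.
\\[1mm]
{\rm (b)} Let $0 < \beta < 1$, and let $k$ be sufficiently large. The potentials
sampled by $f_k = \lambda \chi_{[1-\alpha,1)} + \mu b_k$ generate the subshift
of a primitive substitution. The operators associated with this subshift are
uniformly localized with exponent $\beta$, and their spectrum has box counting
dimension zero.
\end{theorem}

The point is that $\mu$ may be arbitrarily small and $\lambda$ is unrestricted.
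Within distance $\mu$ of the Fibonacci Hamiltonian, the dimension of the
spectrum takes both extreme values, $1$ and $0$, and in both cases transport
stops. In (b) the Lyapunov exponent vanishes on the spectrum \cite{DL2}.
Nevertheless, the proof starts from Theorem~\ref{main}.

Theorem~\ref{main} is proved in two steps. In Section~\ref{confsec} we show
that a zero of $L$ makes the cocycle measurably conjugate to rotations. This
adapts Kotani theory \cite{DS,Si} to a single energy, as Avila and Krikorian
\cite{AK} did for smooth monotonic cocycles. In Section~\ref{obssec} we show
that there is no such conjugacy. As in \cite{DK}, we compare orbits passing on
the two sides of the discontinuity. The new ingredient is a balance of rotation
numbers. A small shift of the phase does not change the rotation number.
However, in the presence of a conjugacy, the increasing part of $f$ raises it,
while the downward jump is unable to lower it. The argument gives no explicit
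lower bound for $L$, and we do not know whether the exceptional energies
allowed by Theorem~\ref{main}(a) can occur. Sections~\ref{locsec} and
\ref{stepsec} and the appendix contain the proofs of Theorems~\ref{loc} and
\ref{fib}.

\section{Pr\"ufer Phases and the Density of States}\label{phasesec}

In this section we set up the oscillation theory used throughout. See
\cite{DF} for the standard facts about ergodic operators that we quote.

We write $\EE$ for integration with respect to $\PP$. For $\omega = (\xi,x)$,
put $\omega^h = (\xi,x+h)$. This map preserves $\PP$ and commutes with $T$.
For $0 < h < 1$, we call $n$ a \textit{wrap site} if the circle coordinate of
$T^n\omega$ lies in $[1-h,1)$. Each site is a wrap site with probability $h$.
If $f$ is monotone, then $V_{\omega^h} \ge V_\omega$ at all other sites.

Let $H_n(\omega)$ be the restriction of $H_\omega$ to $[0,n-1]$, and let
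$P_n(\omega,E) = \det(E - H_n(\omega))$, with $P_0 = 1$ and $P_{-1} = 0$. Then
\begin{equation}\label{entries}
A_n(\omega,E) = \begin{pmatrix} P_n(\omega,E) & -P_{n-1}(T\omega,E) \\
P_{n-1}(\omega,E) & -P_{n-2}(T\omega,E) \end{pmatrix}.
\end{equation}

Let $t \in \R$ represent the line through $(\cos \pi t, \sin \pi t)$. The matrix
$\left( \begin{smallmatrix} -v & -1 \\ 1 & 0 \end{smallmatrix} \right)$ is a
quarter turn followed by the shear $\cot \pi t \mapsto \cot \pi t - v$. We lift
its action to $g_v : \R \to \R$ by composing $t \mapsto t + \frac12$ with the
lift of the shear that fixes the integers. Then $g_v$ is an increasing
homeomorphism that commutes with integer translations, and it is nondecreasing
in $v$. Moreover,
\begin{equation}\label{wrap}
g_v \le g_{v'} + 1 \ \text{ for all } v,v', \qquad
g_v(t) = t + \tfrac12 \ \text{ for all } v \text{ if } t \in \tfrac12 + \Z .
\end{equation}
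For $U \in \R^n$, let $g_U = g_{U(n-1)} \circ \cdots \circ g_{U(0)}$ and
$\tau_n(U) = g_U(0)$. The properties just listed give the following comparison
principle.

\begin{lemma}\label{compare}
If $U \le U'$ outside a set of $N$ sites, then $g_U \le g_{U'} + N$.
\end{lemma}

Let $u$ be a real solution of $u(j+1) + u(j-1) + U(j)u(j) = 0$ such that
$(u(0),u(-1))$ spans the line $t$. We have
$\pi \partial_v g_v = \sin^2(\pi g_v)$, and a unimodular matrix $M$ acts on
lines with derivative $\|Me\|^{-2}$ at the unit vector $e$. Therefore,
\begin{equation}\label{deriv}
\pi \frac{\partial g_U(t)}{\partial U(j)} = \frac{u(j)^2}{u(n)^2 + u(n-1)^2}.
\end{equation}
The number $E$ is an eigenvalue of $H_n(\omega)$ if and only if
$\tau_n(V_\omega - E) \in \frac12 + \Z$. This phase decreases strictly to $0$
as $E \to \infty$, so it differs by at most $\frac12$ from the number of
eigenvalues above $E$. Let $\nu$ be the density of states measure, which has no
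atoms, and let $N$ be its distribution function. Then
\begin{equation}\label{ids}
1 - N(E) = \lim_{n \to \infty} \frac1n \EE \, \tau_n(V_\omega - E), \qquad
L(z) = \int \log |z-t| \, d\nu(t).
\end{equation}
The second identity is the Thouless formula, valid for all complex $z$. The
next lemma is a version of a result in \cite{JK}.

\begin{lemma}\label{lip}
If $f$ is $\gamma$-monotone, then $\nu$ has a density bounded by $1/\gamma$.
Consequently, $L$ is continuous, and
$0 \le L(E+i\eta) - L(E) \le \pi\eta/\gamma$ for $E \in \R$ and $\eta > 0$.
\end{lemma}

\begin{proof}
Away from the wrap sites, $V_{\omega^h} \ge V_\omega + \gamma h$. By
Lemma~\ref{compare},
$\EE \tau_n(V_\omega - E + \gamma h) \le \EE \tau_n(V_\omega - E) + nh$. Hence
$N(E) - N(E-\gamma h) \le h$. The remaining claims follow from the Thouless
formula and $\int_\R \frac12 \log(1+\eta^2/t^2) \, dt = \pi \eta$.
\end{proof}

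\section{Vanishing Lyapunov Exponent and Invariant Sections}\label{confsec}

In this section and the next, we work under the assumptions of
Theorem~\ref{main} and fix $E \in \R$. The matrix $A(\omega) = A_1(\omega,E)$
acts on the upper half-plane $\HH$ by $p \mapsto E - f(\omega) - 1/p$. This is
an isometry for the distance $d$ given by the metric $|dp|/\im p$. An
\textit{invariant section} is a measurable map $p : \Omega \to \HH$ with
$p(T\omega) = A(\omega) \cdot p(\omega)$ almost everywhere.

We identify $\HH$ with the positive definite matrices of determinant one via
$$
Q(p) = \frac{1}{\im p} \begin{pmatrix} |p|^2 & \re p \\ \re p & 1
\end{pmatrix}.
$$
For $M \in \mathrm{SL}(2,\R)$ and $p,p' \in \HH$ we have
\begin{equation}\label{forms}
Q(M \cdot p) = M Q(p) M^{T}, \qquad
e^{-d(p,p')} Q(p) \le Q(p') \le e^{d(p,p')} Q(p).
\end{equation}
By the first identity, it suffices to check the second statement for $p = i$
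and $p'$ on the imaginary axis, where it is clear.

We will use Koml\'os' theorem \cite{Ko}: every sequence that is bounded in
$L^1$ of a finite measure space has a subsequence such that the Ces\`aro means
of each further subsequence converge almost everywhere to the same integrable
function.

\begin{prop}\label{exists}
Suppose $L(E) = 0$, and suppose that $P_{r-1}(T\omega,E) \neq 0$ on a subset of
$K \cap T^{-r}K$ of positive measure. Then there is an invariant section.
\end{prop}

\begin{proof}
Let $K_j$ be the set of $\omega = (\xi,x)$ such that $1/j < x < 1 - 1/j$ and
$$
|f(\omega^h) - f(\omega)| \ge |h|/j \quad \text{ for all } |h| \le 1/j.
$$
By monotonicity it is enough to test rational $h$, so $K_j$ is measurable.
These sets increase with $j$ and cover almost all of $K$. Fix $j$ so that
$$
\Omega_1 = \{ \omega \in K_j \cap T^{-r}K_j : |P_{r-1}(T\omega,E)| \ge 1/j \}
$$
has positive measure. Put $W = \chi_{K_j}$ and $W_\omega(n) = W(T^n\omega)$.
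For $\eta,t \ge 0$, let $L(\eta,t)$ be the Lyapunov exponent obtained when
$E - f$ is replaced by $E - f + i\eta + itW$. It is an infimum of continuous
functions of $(\eta,t)$, and hence upper semicontinuous. Constants $C$ below
may depend on $f$, $E$, $r$, and $j$.

\smallskip
\textit{Step 1. We have $L(0,t) \le 4\pi j^2 t$.} Let $0 < s \le j^{-2}$ and
$h = js$. Then $V_\omega + sW_\omega \le V_{\omega^h}$ away from the wrap sites
of $\omega$, and $V_{\omega^{-h}} \le V_\omega - sW_\omega$ away from those of
$\omega^{-h}$. Lemma~\ref{compare} gives
\begin{equation}\label{wegner}
\EE \big[ \tau_n(V_\omega - E + sW_\omega) - \tau_n(V_\omega - E - sW_\omega)
\big] \le 2j^2 ns .
\end{equation}
This is also true for $s > j^{-2}$, because the difference never exceeds $n$.

Consider the polynomial $P(s) = \det(E - H_n(\omega) - sW_\omega)$, and suppose
it is not identically zero. If $u$ is a null vector at a zero $s_0$, then
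$\langle u, W_\omega u \rangle > 0$, since otherwise $u$ would be a null vector
for every $s$. Taking imaginary parts in
$\langle u, (E - H_n - s_0 W_\omega) u \rangle = 0$ shows that $s_0$ is real.
By \eqref{deriv}, the phase $\tau_n$ has positive derivative at $s_0$, so the
zero is simple. Let $Z(s)$ be the number of zeros in $[-s,s]$, and set $Z = 0$
if $P \equiv 0$. Then \eqref{wegner} yields $\EE Z(s) \le 2j^2 ns + 1$.

For $0 < t' < t$, the function
$F(s) = \frac12 \log \frac{s^2+t^2}{s^2+t'^2}$ decreases to zero on
$[0,\infty)$. We have
$$
|P(-it)| = e^Y |P(-it')|, \qquad Y = \int_0^\infty Z(s) |F'(s)| \, ds \ge 0,
$$
and
$$
\EE Y \le 2j^2 n \int_0^\infty F(s) \, ds + F(0) \le \pi j^2 nt + \log(t/t').
$$
Apply this to each of the four entries in \eqref{entries}, divide by $n$, and
let $n \to \infty$. We obtain $L(0,t) \le L(0,t') + 4\pi j^2 t$. Now let
$t' \to 0$ and use upper semicontinuity together with $L(0,0) = 0$.

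\smallskip
\textit{Step 2. Almost invariant sections.} For $0 < t \le 1$, choose
$\eta \in (0,1]$ such that $L(\eta,t) \le L(0,t) + t \le Ct$. Put
$\zeta = \eta + tW$. The maps $p \mapsto E - f + i\zeta - 1/p$ send
$\{ \im p \ge \eta \}$ into a fixed compact subset of this half-plane, and they
contract $d$ uniformly there. Iterating from the distant past, we find a
bounded measurable function $p$ with $y = \im p \ge \eta$ and
$$
p \circ T = E - f + i\zeta - 1/p, \qquad y \circ T = \zeta + y/|p|^2 .
$$
The complex one-step matrix maps $(p,1)$ to $p \, (p \circ T,1)$. Hence
$\EE \log|p| \le L(\eta,t)$. Also,
$$
d(p \circ T, A \cdot p) = \log \frac{y \circ T}{y \circ T - \zeta}
= \log y \circ T - \log y + 2 \log |p|,
$$
and the middle expression is at least $\zeta/(y \circ T) \ge tW/(y \circ T)$.
Taking expectations gives
\begin{equation}\label{kotani}
\EE \, d(p \circ T, A \cdot p) \le Ct, \qquad \EE \, \frac{W}{y \circ T} \le C.
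\end{equation}

\smallskip
\textit{Step 3. The limit.} Let $p_k$ be the section for $t = 2^{-k}$, and put
$y_k = \im p_k$ and $Q_k = Q(p_k)$. The first bound in \eqref{kotani} is
summable in $k$. So for almost every $\omega$ and every $n \ge 1$,
\begin{equation}\label{almost}
D_{k,n}(\omega) := d\big( p_k(T^n\omega), A_n(\omega,E) \cdot p_k(\omega) \big)
\to 0 \quad \text{ as } k \to \infty.
\end{equation}
For $\omega \in \Omega_1$, the second row of $M = A_r(T\omega,E)$ is bounded,
and its first entry has modulus at least $1/j$. Therefore
$\tr Q \le C(Q_{22} + (MQM^T)_{22})$ for every positive definite $Q$. With
\eqref{forms}, this gives
$$
e^{-D_{k,r}(T\omega)} \tr Q_k(T\omega) \le C \left(
\frac{W(\omega)}{y_k(T\omega)} + \frac{W(T^r\omega)}{y_k(T^{r+1}\omega)}
\right), \qquad \omega \in \Omega_1 .
$$
By \eqref{kotani}, the sequence $e^{-D_{k,r}} Q_k$ is bounded in
$L^1(T\Omega_1)$. We apply Koml\'os' theorem to its entries and pass to a
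subsequence whose Ces\`aro means converge almost everywhere on $T\Omega_1$.

If positive definite matrices satisfy
$e^{-\e_k} R_k \le R_k' \le e^{\e_k} R_k$ with $\e_k \to 0$, and the Ces\`aro
means of $R_k$ converge, then those of $R_k'$ converge to the same limit. By
\eqref{forms} and \eqref{almost}, the Ces\`aro means of $Q_k$ therefore converge
almost everywhere on $\bigcup_{n \ge 1} T^n \Omega_1$. This set has full
measure by ergodicity, and the limit satisfies
$Q_\infty \circ T = A Q_\infty A^T$. Since $\sqrt{\det}$ is concave on positive
definite $2 \times 2$ matrices, $\det Q_\infty \ge 1$. Thus
$Q_\infty/\sqrt{\det Q_\infty}$ defines an invariant section.
\end{proof}

\section{An Obstruction to the Existence of Invariant Sections}\label{obssec}

In this section we show that invariant sections do not exist, and we complete
the proof of Theorem~\ref{main}. Arguments of points in $\HH$ are taken in
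$(0,\pi)$. For fixed $c$ with $\im c \ge 0$, the function
$p \mapsto \arg(c - \bar p)$ has Euclidean gradient of length at most
$1/\im p$. Hence
\begin{equation}\label{arglip}
|\arg(c - \bar p) - \arg(c - \bar p')| \le d(p,p').
\end{equation}

Let $V,V'$ be two potentials, and let $p_n,p_n' \in \HH$ satisfy
$$
p_{n+1} = E - V(n) - 1/p_n, \qquad p_{n+1}' = E - V'(n) - 1/p_n'.
$$
Put $\Delta_n = V'(n) - V(n)$, $z_n = p_n - \bar p_n' \in \HH$, and
$\rho_n = \min \{ d(p_n,p_n'), 2 \}$. We measure the difference in rotation at
site $n$ by
\begin{equation}\label{theta}
\vartheta_n = \arg(z_{n+1} - \Delta_n) - \arg z_{n+1}
= \int_0^{\Delta_n} \frac{\im z_{n+1}}{|z_{n+1} - s|^2} \, ds .
\end{equation}
Note that $|\vartheta_n| < \pi$, and that $\vartheta_n \ge 0$ if
$\Delta_n \ge 0$.

\begin{lemma}\label{block}
{\rm (a)} We have
$\vartheta_n = \arg p_n' - \arg p_n + \arg z_n - \arg z_{n+1}$.
\\[1mm]
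{\rm (b)} If $\Delta_n \ge 0$ at all sites of $[b,c-1]$ with at most one
exception, then
$$
\sum_{n=b}^{c-1} \vartheta_n \ge -2(\rho_b + \rho_c).
$$
\end{lemma}

The bound in (b) does not involve the size of the exceptional $\Delta_n$ or the
length of the interval. This is what makes the proof work.

\begin{proof}
(a) The recursions give $z_{n+1} - \Delta_n = z_n/(p_n \bar p_n')$. So the
identity holds modulo $2\pi$. It is exact when $p_n = p_n'$, and hence always,
by continuity in $(p_n,p_n') \in \HH^2$.

(b) The sum is at least $-\pi$, so we may assume $\rho_b,\rho_c < 2$. For
$p \in \HH$, define an increasing homeomorphism $\Phi_p$ of $\R$, commuting
with integer translations, by
$$
\Phi_p(0) = 0, \qquad
\pi \Phi_p(t) = \arg(\cot \pi t - \bar p) \quad \text{ for } 0 < t < 1 .
$$
It lifts the real affine map, in the variable $\cot \pi t$, that sends $p$ to
$i$. Thus $\Phi_{p_{n+1}} \circ g_{V(n)-E} \circ \Phi_{p_n}^{-1}$ lifts a
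M\"obius map fixing $i$, and so it is a translation. Its value at $0$ is
$$
\pi^{-1} \arg(E - V(n) - \bar p_{n+1}) = \pi^{-1} \arg p_n .
$$
Consequently, for any orbit $t_{n+1} = g_{V(n)-E}(t_n)$,
\begin{equation}\label{rot}
\sum_{n=b}^{c-1} \arg p_n = \pi \Phi_{p_c}(t_c) - \pi \Phi_{p_b}(t_b).
\end{equation}
The same holds for the primed quantities.

Let $l \in [b,c-1]$ be such that $\Delta_n \ge 0$ for $n \neq l$. Choose the
orbit with $t_l = \frac12$, and let $t_n'$ be the orbit for $V'$ with
$t_b' = t_b$. By monotonicity, $t_l' \ge t_l$. By the second part of
\eqref{wrap},
$$
t_{l+1}' \ge g_{V'(l)-E}(t_l) = t_{l+1}.
$$
Using monotonicity again, we get $t_c' \ge t_c$. Now \eqref{rot} and
\eqref{arglip} yield
$$
\sum_{n=b}^{c-1} (\arg p_n' - \arg p_n) \ge -\rho_b - \rho_c .
$$
Finally, \eqref{arglip} shows that $|\arg z_n - \pi/2| \le d(p_n,p_n')$. The
claim follows by summing the identity in (a).
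\end{proof}

\begin{prop}\label{none}
There is no invariant section.
\end{prop}

\begin{proof}
Suppose $p$ is one. For small $h > 0$, we apply the preceding discussion to
$$
V = V_\omega, \quad V' = V_{\omega^h}, \quad p_n = p(T^n\omega), \quad
p_n' = p(T^n\omega^h).
$$
Write $\vartheta(\omega) = \vartheta_0$ and $\rho(\omega) = \rho_0$, so that
$\vartheta_n = \vartheta \circ T^n$ and $\rho_n = \rho \circ T^n$. Since both
$T$ and $\omega \mapsto \omega^h$ preserve $\PP$, Lemma~\ref{block}(a) gives
\begin{equation}\label{balance}
\EE \, \vartheta = 0 .
\end{equation}
As $h \to 0$, we have $p(\omega^h) \to p(\omega)$ in measure, because
translation is continuous in measure. Hence $\EE \rho \to 0$. Moreover, by
\eqref{theta},
$$
\frac{\vartheta}{h} \to \frac{\partial_x f}{2 \im p \circ T}
\quad \text{ in measure.}
$$
The limit is positive on $K$. So there is $c > 0$ such that
\begin{equation}\label{gain}
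\PP(\vartheta > ch) \ge 3c \quad \text{ for all sufficiently small } h.
\end{equation}

Put $\e = \min \{ c/3, c^2/\pi \}$. Take $\sigma < \e$ and a sequence
$h \to 0$ as in (R), and let $N = \lfloor \sigma/(2h) \rfloor$. Let
$\mathcal{W} = X \times [1-h,1)$, and let $\mathcal{W}_0$ be the part of
$\mathcal{W}$ on which $\|a_n(\xi)\| \ge h$ for all $0 < |n| \le 2N$. Then
$\PP(\mathcal{W} \setminus \mathcal{W}_0) \le \e h$, so that
\begin{equation}\label{part1}
\int_{\mathcal{W} \setminus \mathcal{W}_0} \vartheta \, d\PP \ge -\pi \e h
\ge -c^2 h .
\end{equation}

For $\omega \in \mathcal{W}_0$, the only wrap site in $[-2N,2N]$ is $0$. The
sets $T^n \mathcal{W}_0$, $|n| \le N$, are therefore disjoint, and their union
$\mathcal{T}$ meets $\mathcal{W}$ exactly in $\mathcal{W}_0$. For almost every
$\omega \in \mathcal{W}_0$ and $1 \le j \le N$, Lemma~\ref{block}(b) gives
$$
\sum_{|n| \le N} \vartheta_n \ge \sum_{n=-j}^{j-1} \vartheta_n
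\ge -2(\rho_{-j} + \rho_j).
$$
Average over $j$ and integrate over $\mathcal{W}_0$. Since $Nh \to \sigma/2$,
we obtain
\begin{equation}\label{part2}
\int_{\mathcal{T}} \vartheta \, d\PP \ge -\frac{2}{N} \, \EE \rho = -o(h).
\end{equation}

On the rest of $\Omega$ we have $\vartheta \ge 0$. For small $h$, the measure of
$\mathcal{T} \cup \mathcal{W}$ is at most $(2N+2)h \le 3\sigma \le c$. By
\eqref{gain}, the integral of $\vartheta$ over the complement is at least
$2c^2 h$. Adding \eqref{part1} and \eqref{part2}, we find
$\EE \vartheta \ge c^2 h - o(h)$. This contradicts \eqref{balance}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The sets $K, T^{-1}K, \ldots, T^{-(r-1)}K$ are disjoint up to null sets, so
$r \le 1/\PP(K)$. If $L(E) = 0$, Propositions~\ref{exists} and \ref{none} show
that $P_{r-1}(T\omega,E) = 0$ for almost every $\omega \in K \cap T^{-r}K$. If
there were $r$ such energies, then for some $\omega$ they would all be zeros of
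the monic polynomial $P_{r-1}(T\omega,\cdot)$ of degree $r-1$. This proves (a).
In (b), $K$ has full measure, so $r = 1$ and $L$ has no zeros. By
Lemma~\ref{lip}, $L$ is continuous, and it tends to infinity as
$|E| \to \infty$.
\end{proof}

\section{Determinants, Resonances, and Uniform Localization}\label{locsec}

From now on we consider \eqref{oper} with monotone $f$. In this section we
prove a criterion for uniform localization and deduce Theorem~\ref{loc} and
Theorem~\ref{fib}(a). The comparison of eigenvalue counting functions and the
count of resonant phases follow ideas of \cite{JK}. The use of regular and
singular sites follows \cite{J}.

By a \textit{denominator} we mean the denominator of a continued fraction
convergent of $\alpha$. Fix a compact interval
$\mathcal{I} \supseteq [\inf f - 2, \sup f + 2]$ and let $D \ge 4$ be its
length. For $E \in \mathcal{I}$ and $s \ge 1$, put $\eta_s = De^{-s}$ and
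$$
\ell(s) = L(E + i\eta_s) \ge 0, \qquad
w(s) = -\ell'(s) = \int \frac{\eta_s^2}{(E-t)^2 + \eta_s^2} \, d\nu(t).
$$
We will use the elementary bound
\begin{equation}\label{var}
\operatorname{Var}_{t \in \mathcal{I}} \log|E + i\eta_s - t|
\le \log(1+e^{2s}) \le 3s .
\end{equation}

\begin{lemma}\label{det}
Let $q$ be a denominator, $x \in \T$, $E \in \mathcal{I}$, and $s \ge 1$.
\\[1mm]
{\rm (a)} For every $n \ge 0$, we have
$\log \|A_n(x,E)\| \le (n/q+1)(q\ell(s) + 23s)$.
\\[1mm]
{\rm (b)} If $H_q(x)$ has no eigenvalue within $\eta_s$ of $E$, then
$$
\log |P_q(x,E)| \ge q\ell(s) - qw(s) - 35s .
$$
\end{lemma}

\begin{proof}
Let $N_q(x,t)$ be the number of eigenvalues of $H_q(x)$ that are at most $t$.
We claim that
\begin{equation}\label{disc}
|N_q(x,t) - qN(t)| \le 7 \quad \text{ for all } x,t.
\end{equation}
We may assume $q > 7$. Let $p/q$ be the corresponding convergent. The errors
$j(\alpha - p/q)$, $0 \le j < q$, lie in an interval of length less than $1/q$.
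Given $x,y$, choose $b$ with $y - x - bp/q \in [1/q,2/q)$ modulo $1$, and let
$j^* \in [0,q-1]$ be congruent to $j+b$ modulo $q$. Then
$(y + j\alpha) - (x + j^*\alpha) \in (0,3/q)$ modulo $1$. Thus
$V_y(j) \ge V_x(j^*)$ unless $x + j^*\alpha \in [-3/q,0)$ modulo $1$, which
happens for at most four $j$. The restriction with periodic boundary conditions
has the same spectrum after a cyclic permutation of the potential. Adding or
removing one bond changes a counting function by at most one. Hence
$N_q(y,t) \le N_q(x,t) + 6$. Cutting a long interval into pieces of length $q$
shows that $|\int N_q(x,t) \, dx - qN(t)| \le 1$, and \eqref{disc} follows.

Put $z = E + i\eta_s$. Integration by parts, \eqref{var}, and \eqref{disc} give
\begin{equation}\label{complexdet}
\big| \log|P_q(x,z)| - q\ell(s) \big| \le 21 s .
\end{equation}
For $0 \le n < q$, the quotient $P_n(x,z)/P_q(x,z)$ is an entry of
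$(z - H_q(x))^{-1}$, so its modulus is at most $1/\eta_s \le e^s$. Since
$|P_n(x,E)| \le |P_n(x,z)|$, we get $\log|P_n(x,E)| \le q\ell(s) + 22s$ for
$n \le q$. Now (a) follows from \eqref{entries} and submultiplicativity.

In (b), let $E_j$ be the eigenvalues of $H_q(x)$. We use
$\frac12 \log(1+v) \le v/(1+v)$ for $0 \le v \le 1$, and then \eqref{disc}, to
find
$$
\log \left| \frac{P_q(x,z)}{P_q(x,E)} \right|
\le \sum_j \frac{\eta_s^2}{(E-E_j)^2 + \eta_s^2} \le qw(s) + 14 .
$$
Combine this with \eqref{complexdet}.
\end{proof}

For $x \in \R$, define the lifted phase
$$
\hat\tau_n(x,E) = \tau_n(V_x - E) + \sum_{j=0}^{n-1}
\lfloor x + j\alpha \rfloor .
$$
It is nondecreasing in $x$ by Lemma~\ref{compare}, and
$\hat\tau_n(x+1,E) = \hat\tau_n(x,E) + n$. We call $(q,\ell,\delta)$ a
\textit{good scale} for $E$ if $q > 10$, $q\ell \ge 20$, $\delta > 0$, and there
is $\eta > 0$ such that for all $x$,
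\begin{itemize}
\item[(i)] $\log|P_n(x,E)| \le n\ell + q\ell/20$ for $0 \le n \le q$;
\item[(ii)] $\log|P_q(x,E)| \ge q\ell - q\ell/20$, unless $H_q(x)$ has an
eigenvalue in $[E-\eta,E+\eta]$;
\item[(iii)] $\hat\tau_q(x,E') < \hat\tau_q(x+\delta,E'')$ for all
$E',E'' \in [E-\eta,E+\eta]$.
\end{itemize}

\begin{prop}\label{crit}
Let $0 < \beta \le 1$ and $C_0,c_0 > 0$. Suppose every $E \in \mathcal{I}$ has
good scales $(q_j,\ell_j,\delta_j)$, $j \ge 0$, such that $q_0 \le C_0$,
$q_j \to \infty$, $q_j \ell_j \ge c_0 q_j^\beta$, and
\begin{equation}\label{sep}
\|n\alpha\| \ge \delta_j \quad \text{ for } 0 < n \le 3q_{j+1}.
\end{equation}
Consider all potentials that agree on each finite interval with some $V_x$. The
associated operators are uniformly localized with exponent $\beta$.
\end{prop}

\begin{proof}
Fix such a potential, an energy $E \in \mathcal{I}$, and a scale
$(q,\ell,\delta) = (q_j,\ell_j,\delta_j)$ with $q_j \le q_{j+1}$. Call a phase
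$x$ resonant if $H_q(x)$ has an eigenvalue in $[E-\eta,E+\eta]$.

There are at most $q$ resonant phases with mutual distances at least $\delta$ in
$\T$. Indeed, let $x_1 < \cdots < x_N < x_{N+1} = x_1 + 1$ represent such
phases, with eigenvalues $E_1,\ldots,E_N$ and $E_{N+1} = E_1$. The numbers
$\hat\tau_q(x_i,E_i)$ lie in $\frac12 + \Z$ and increase strictly by (iii). Their
total increase is $q$, so $N \le q$.

Call a site $y$ \textit{$j$-regular} if every solution of $Hu = Eu$ satisfies
$$
|u(y)| \le 2e^{-q\ell/10} \max_{|n-y| \le q} |u(n)|,
$$
and \textit{$j$-singular} otherwise. Let the potential agree with $V_x$ on a
sufficiently long interval, and let $b \in [y-4q/5, y-q/5]$ be an integer.
Suppose $x + b\alpha$ is not resonant. By Cramer's rule, the Green function of
$[b,b+q-1]$ between $y$ and either endpoint is, up to sign, a quotient
$P_n/P_q$ with $n \le 4q/5$. By (i) and (ii), its modulus is at most
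$e^{-q\ell/10}$. So $y$ is $j$-regular.

A $j$-singular site therefore produces more than $q/2$ resonant phases. Two
such sites at a distance in $[q_j,2q_{j+1}]$ would produce more than $q$, and
these would be $\delta$-separated by \eqref{sep}. This is impossible.

Now let $n_0$ be $j$-singular and $q_j \le R := |y-n_0| < q_{j+1}$. All sites at
a distance in $[q_j,2R]$ from $n_0$ are $j$-regular. We iterate the regularity
bound $\lfloor R/q_j \rfloor \ge R/(2q_j)$ times, and use
$2e^{-q\ell/10} \le e^{-q\ell/20}$ and $\ell_j R \ge c_0 R^\beta$. This gives
\begin{equation}\label{decay}
|u(y)| \le e^{-c_0 R^\beta/40} \max_{|n-n_0| \le 2R} |u(n)| .
\end{equation}
For every $R \ge q_0$, the largest $j$ with $q_j \le R$ satisfies
$R < q_{j+1}$, and it tends to infinity with $R$.

If $u$ is polynomially bounded and $u(n_0) \neq 0$, then $n_0$ is $j$-singular
for all large $j$. Thus $u \in \ell^2(\Z)$ by \eqref{decay}. Spectrally almost
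every energy admits a nonzero polynomially bounded solution, so the spectrum is
pure point. For an eigenfunction $\psi$, let $n_\psi$ be a point where $|\psi|$
is maximal. It is $j$-singular for every $j$, and \eqref{decay} gives the first
bound in \eqref{ule}. Grouping the eigenfunctions by their centers and using
$\sum_\psi |\psi(y)|^2 = 1$, we get
$$
\sum_\psi |\psi(n)\psi(m)| \le C^2 \sum_{y \in \Z}
e^{-c|n-y|^\beta - c|m-y|^\beta} \le C' e^{-c|n-m|^\beta/2}.
$$
This implies the second bound, after adjusting the constants.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{loc}]
By Theorem~\ref{main}, $L_* = \inf L > 0$. We claim that
$(q,L(E),3\eta/\gamma)$, with $\eta = De^{-\sqrt q}$, is a good scale for every
$E \in \mathcal{I}$ once the denominator $q$ is large enough.

Fix $s$ with $\pi\eta_s/\gamma \le L_*/100$, and then a denominator $q'$ with
$23s \le q'L_*/100$. Lemmas~\ref{lip} and \ref{det}(a) give
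$\log\|A_n\| \le 1.02\,(n+q')L(E)$. This implies (i) for $q \ge 40q'$.
Lemma~\ref{lip} also gives $w(\sqrt q) \le \pi\eta/\gamma$ and
$\ell(\sqrt q) \ge L(E)$. So (ii) follows for large $q$ from
Lemma~\ref{det}(b). Finally, with $\delta = 3\eta/\gamma$, Lemma~\ref{compare}
yields
$$
\hat\tau_q(x+\delta,E'') \ge \hat\tau_q(x,E''-3\eta) > \hat\tau_q(x,E'),
$$
which is (iii).

Consecutive denominators of a Diophantine number satisfy
$q_{j+1} \le Cq_j^\tau$. Hence \eqref{sep} holds for all large denominators, and
Proposition~\ref{crit} applies with $\beta = 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fib}{\rm (a)}]
The function $f$ is $\mu$-monotone, so Theorem~\ref{loc} applies. Since $f$ is
right-continuous, strong approximation shows that the spectrum $\Sigma$ does
not depend on $x$. It is the support of $\nu$, whose density is at most $1/\mu$.
It suffices to show that the density is at least $1/\mu$ almost everywhere on
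$\Sigma$.

Let $E \in \Sigma$, let $n$ be large, and put $h = n^{-2}$. Approximate $E$ by
an eigenvalue, translate the center of the eigenfunction to the origin, and
truncate. We obtain a phase $x$ and a unit vector $\psi$ supported in $[-n,n]$
with $\|(H_x - E)\psi\| \le Ce^{-cn}$.

As a function of the phase, the potential on $[-n,n]$ jumps only at the points
$-j\alpha$, $-n \le j \le n+1$. These are more than $2h$ apart. Hence, for
$J = [0,h]$ or $J = [-h,0]$, we have $V_{x+t} = V_x + \mu t$ on $[-n,n]$ for all
$t \in J$. Let $I$ be the $e^{-cn/2}$-neighborhood of $E + \mu J$. Then
$\|\chi_I(H_{x+t})\psi\| = 1 - o(1)$, uniformly for $t \in J$. The arcs
$x + j\alpha + J$, $|j| \le n$, are disjoint, and
$\nu(I) = \int \langle \delta_0, \chi_I(H_y) \delta_0 \rangle \, dy$. Therefore,
$$
\nu(I) \ge \int_J \sum_{|j| \le n}
\langle \delta_j, \chi_I(H_{x+t}) \delta_j \rangle \, dt
\ge \int_J \|\chi_I(H_{x+t})\psi\|^2 \, dt = (1-o(1)) \frac{|I|}{\mu}.
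$$
Since $E \in I$, the Lebesgue differentiation theorem completes the proof.
\end{proof}

\section{Finitely Valued Perturbations of the Fibonacci
Potential}\label{stepsec}

In this section we prove the spectral statements of Theorem~\ref{fib}(b). The
substitution is constructed in the appendix. We show that the exponent
$\ell(s)$ for $f_k$ starts out close to the positive exponent for $f$, and then
decays only like a small power of $s$.

Here $\alpha = \phi^{-1}$, and the denominators are the Fibonacci numbers. We
use three standard facts. First, $\|n\alpha\| \ge 1/(3|n|)$ for $n \neq 0$.
Second, every interval $[Y,2Y]$ with $Y \ge 1$ contains a Fibonacci number.
Third, $n$ consecutive multiples of $\alpha$ leave only gaps shorter than $4/n$
in $\T$. Put
$$
\e = 8/k^2, \qquad \kappa = \min \{ 1, \mu/(8k^2) \}, \qquad
\mathcal{I} = [-2,\lambda+\mu+2].
$$
The objects $V_x$, $A_n$, $\hat\tau_n$, $\nu$, $\ell$, and $w$ now refer to
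$f_k$. The letter $L$ refers to the function $f$ of Theorem~\ref{fib}(a).

\begin{lemma}\label{fill}
{\rm (a)} Distinct points of $B_k$ are at least $1/(8k^2)$ apart.
\\[1mm]
{\rm (b)} For every $x \in \R$ and every integer $R \ge 2$, there is
$m \in [0,R-2]$ such that both $(x,x+\e/R] + m\alpha$ and
$(x,x+\e/R] + (m+1)\alpha$ meet $B_k + \Z$.
\end{lemma}

\begin{proof}
For distinct $y_1,y_2 \in B_k$, the number $k(y_1-y_2)$ is a nonzero algebraic
integer. So $k^2 |y_1-y_2| \, |y_1'-y_2'| \ge 1$, which gives (a).

If $y = (i+j\alpha)/k \in [0,1)$ with $i,j \in \Z$ and $|j| \le k$, then
$|y'| = |y - j\sqrt5/k| < 4$. Hence $B_k + \Z$ contains both $y$ and $y+\alpha$
whenever $y = (i+j\alpha)/k$ with $i \in \Z$ and $-k \le j < 0$. The points
$y - m\alpha$, $0 \le m \le R-2$, are all numbers $(i+j\alpha)/k$ with
$i \in \Z$ and $j$ in a set of $k(R-1)$ consecutive integers. Their gaps are
shorter than $4/(k^2(R-1)) \le \e/R$.
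\end{proof}

The next lemma replaces the Lipschitz bound of Lemma~\ref{lip}.

\begin{lemma}\label{stepcomp}
Let $R \ge 2$. Suppose $\|A_n(x,E)\| \le e^\Gamma$ for all $x$ and
$0 \le n \le 2R$, and let $0 < \eta \le \kappa e^{-3\Gamma}/(128R)$. Then
$$
\hat\tau_n(x,E') < \hat\tau_n(x+\e/R,E'')
$$
for all $x$, $n \ge R$, and $E',E'' \in [E-\eta,E+\eta]$. In particular,
$\nu([E-\eta,E+\eta]) \le \e/R$.
\end{lemma}

\begin{proof}
Split $[0,n-1]$ into blocks with lengths in $[R,2R)$. In each block choose a
pair $m,m+1$ by Lemma~\ref{fill}(b), and let $\chi$ be the indicator function of
the chosen sites. Put $\kappa' = \kappa e^{-\Gamma}/8$. By Lemma~\ref{fill}(a),
$V_{x+\e/R} \ge V_x + \kappa'\chi$ away from the wrap sites. By
Lemma~\ref{compare}, it suffices to show that $g_{U_0} < g_{U_1}$ on each block,
where
$$
U_\sigma = (1-\sigma)(V_x - E') + \sigma(V_x + \kappa'\chi - E''), \qquad
0 \le \sigma \le 1.
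$$
On the block, the $\ell^1$ distance from $U_\sigma$ to $V_x - E$ is at most
$2\kappa' + 2R\eta \le 3\kappa'$. Expanding the products, we see that the
transfer matrices of $U_\sigma$ within the block have norm at most
$e^\Gamma \exp(3\kappa' e^\Gamma) < 2e^\Gamma$. So every nonzero real solution
satisfies
$$
2\eta \sum_j u(j)^2 < 16R\eta e^{2\Gamma} \big( u(m)^2 + u(m+1)^2 \big)
\le \kappa' \big( u(m)^2 + u(m+1)^2 \big),
$$
where the sum runs over the block. By \eqref{deriv},
$\partial_\sigma g_{U_\sigma} > 0$, as required. For the last claim, take
$E' = E-\eta$ and $E'' = E+\eta$, integrate over $x \in [0,1]$, and use
\eqref{ids}.
\end{proof}

For $E \in \mathcal{I}$, set
$$
s_j = 200^j \cdot 3\log k, \qquad \ell_j = \ell(s_j), \qquad
R_j = \lceil s_j/\ell_j \rceil .
$$

\begin{lemma}\label{flow}
If $k$ is sufficiently large, the following hold for all $E \in \mathcal{I}$ and
$j \ge 0$.
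\\[1mm]
{\rm (a)} We have $2 \le s_j/\ell_j \le e^{s_j}$ and $\ell_{j+1} \ge \ell_j/2$.
\\[1mm]
{\rm (b)} Lemma~\ref{stepcomp} applies with $R = R_j$ and
$\eta = \eta_{s_{j+1}}$. Moreover, $w(s) \le 2\e/R_j$ for $s \ge s_{j+1}$.
\\[1mm]
{\rm (c)} We have $\ell_j \ge c s_j^{1-1/\beta}$, with $c > 0$ independent of $E$
and $j$.
\end{lemma}

\begin{proof}
Lemma~\ref{fill}(b) with $R = 2$ shows that $f - \mu\e \le f_k \le f$. By
Lemma~\ref{lip}, the integrated densities of states for $f$ and $f_k$ differ by
at most $\e$. With \eqref{var} and Lemma~\ref{lip}, this gives
$$
|\ell(s) - L(E)| \le 3\e s + \pi De^{-s}/\mu .
$$
So $\ell_0$ and $\ell_1$ converge to $L(E)$ as $k \to \infty$, uniformly on
$\mathcal{I}$. By Theorem~\ref{main}, $\inf L > 0$. Hence (a) holds for $j = 0$
when $k$ is large. We may also assume that
$$
e^{s_0} = k^3 \ge \max \{ D/\kappa, 1/\e \}, \qquad
\theta := 1 - 16 \cdot 10^4 \e \ge \max \{ 1/2, 200^{1-1/\beta} \}.
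$$

Suppose (a) holds for $j$. Then $R_j \ell_j \le 2s_j$ and $R_j \le 2e^{s_j}$.
Lemma~\ref{det}(a), with $s = s_j$ and a denominator in $[2R_j,4R_j]$, shows that
we may take $\Gamma = 62s_j$ in Lemma~\ref{stepcomp}. That lemma therefore
applies to every $\eta \le De^{-194 s_j}$. For $s \ge s_{j+1}$, we split the
integral defining $w(s)$ at distance $De^{-194 s_j}$ from $E$ and find
$$
w(s) \le \e/R_j + e^{-12 s_j} \le 2\e/R_j .
$$
This proves (b) for $j$. It follows that
$$
\ell_{j+1} - \ell_{j+2} = \int_{s_{j+1}}^{s_{j+2}} w(s) \, ds
\le 8 \cdot 10^4 \e \, \ell_j \le 16 \cdot 10^4 \e \, \ell_{j+1}.
$$
Thus $\ell_{j+2} \ge \theta \ell_{j+1}$. Also, $s_{j+1}/\ell_{j+1}$ lies between
$s_j/\ell_j$ and $400 s_j/\ell_j$. So (a) holds for $j+1$, which closes the
induction. Finally, $\ell_j \ge \theta^j \ell_0/2$ gives (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fib}{\rm (b)}]
Let $\Lambda = 10^6$, and take $k$ so large that Lemma~\ref{flow} holds and
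$14400 \Lambda^2 \e \le 1$. Choose denominators
$$
q_j' \in [\Lambda R_j, 2\Lambda R_j], \qquad
q_j \in [\Lambda^2 R_j, 2\Lambda^2 R_j].
$$
We claim that $(q_j,\ell_{j+1},\e/R_j)$ is a good scale for $E$, with
$\eta = \eta_{s_{j+1}}$. By Lemma~\ref{flow}(a),
$s_j/2 \le R_j \ell_{j+1} \le 2s_j$. In particular,
$q_j \ell_{j+1}/20 \ge \Lambda^2 s_j/40$. For $n \le q_j$, Lemma~\ref{det}(a),
with $q_j'$ and $s_{j+1}$, gives
$$
\log \|A_n\| \le n\ell_{j+1} + 4\Lambda s_j + 4600 (2\Lambda+1) s_j
\le n\ell_{j+1} + q_j \ell_{j+1}/20 .
$$
This implies (i). Condition (ii) follows from Lemma~\ref{det}(b), because
$$
q_j w(s_{j+1}) + 35 s_{j+1} \le 4\Lambda^2 \e + 7000 s_j
\le q_j \ell_{j+1}/20 .
$$
Condition (iii) is contained in Lemma~\ref{flow}(b).

We have $R_{j+1} \le 800 R_j$. So for $0 < n \le 3q_{j+1}$,
$$
\|n\alpha\| \ge \frac{1}{9q_{j+1}} \ge \frac{1}{14400 \Lambda^2 R_j}
\ge \frac{\e}{R_j},
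$$
which is \eqref{sep}. By Lemma~\ref{flow}(c), $q_j \le Cs_j^{1/\beta}$. Hence
$q_0$ is bounded uniformly in $E$, and
$q_j \ell_{j+1} \ge s_j/2 \ge c_0 q_j^\beta$. Also,
$q_j \ge s_j/\ell_0 \to \infty$. Proposition~\ref{crit} now gives uniform
localization for every element of the subshift.

At most $(2n+1) \# B_k$ words of length $2n+1$ occur in the subshift. Truncating
eigenfunctions around their centers, we see that every point of the spectrum
lies within $Ce^{-cn^\beta}$ of an eigenvalue of the Jacobi matrix of one of
these words. So $O(n^2)$ intervals of length $2Ce^{-cn^\beta}$ cover the
spectrum, and its box counting dimension is zero.
\end{proof}

\begin{appendix}

\section{The Substitution Associated with the Step Potentials}

The set $B_k$ contains $0$ and $1-\alpha = \alpha^2$. It cuts $[0,1)$ into
half-open intervals, which we take as the letters of an alphabet $\mathcal{A}$.
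The function $f_k$ is constant on each letter, and different letters receive
different values.

Let $\mathcal{R}$ be the rotation by $\alpha$ on $[0,1)$, and let $x \in [0,1)$.
The orbit of $\alpha^2 x$ visits
$$
\alpha^2 x, \qquad \alpha^2 x + \alpha, \qquad \text{and, only if }
x \ge \alpha^2, \quad \alpha^2 x + \alpha^3 .
$$
It then returns to $[0,\alpha^2)$ at the point $\alpha^2 \mathcal{R}(x)$.

For $I \in \mathcal{A}$, each of the corresponding two or three intervals
$\alpha^2 I + c$, $c \in \{0,\alpha,\alpha^3\}$, lies in a single letter.
Otherwise, there would be $b \in B_k$ such that $y = \phi^2(b-c)$ is an interior
point of $I$. But $ky \in \Z[\alpha]$ and $|y'| \le \alpha^2(4+\phi^3) < 4$. So
$y \in B_k$, a contradiction.

Let $\mathcal{S}(I)$ be the word formed by these two or three letters, in the
order in which they are visited. The forward itinerary of $\alpha^2 x$ is then
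the image under $\mathcal{S}$ of that of $x$. Hence $\mathcal{S}^n(I)$ is an
initial segment of an itinerary, of length at least $2^n$. Every word that
occurs in an itinerary is the initial segment for all points of some interval.
By minimality of $\mathcal{R}$, it occurs in every sufficiently long segment of
every itinerary. It follows that $\mathcal{S}$ is primitive, and that its
subshift is the one generated by the itineraries. This completes the proof of
Theorem~\ref{fib}.

\end{appendix}

\end{document}
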